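\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Absence of Thermal Topological Order in Two Dimensions]{Absence of Thermal Topological Order for Arbitrary Two-Dimensional Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
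The range of the circuits needed to prepare a quantum state has become a standard way of describing its order. A mixed state is called topologically ordered if it cannot be approximated by a mixture of states prepared by circuits whose range is small compared with the system. Hastings (2011) proved that commuting projector Hamiltonians in two dimensions have no such order at any positive temperature, and asked what happens for arbitrary two-dimensional Hamiltonians. In this paper we answer his question for spin systems with bounded finite-range interactions. We show that at every positive temperature the Gibbs state on an $L\times L$ lattice is within $L^{-\alpha}$, in trace norm, of a mixture of states prepared by circuits of range $L^{1-\alpha}$, where $\alpha>0$ does not depend on $L$. No commutativity, translation invariance or decay of correlations is assumed. First, we demonstrate that the Gibbs state is close to a mixture of Gibbs states of Hamiltonians with small holes. We then use conditional independence across necks that narrow towards the holes to cut each of these states into unentangled cells. We conclude by showing that no circuit of sublinear range turns a two-dimensional Gibbs state into a state of the toric code.
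\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Classifying many-body states by the circuits that prepare them has proved useful both in condensed matter physics and in quantum information theory. A pure state on a lattice of side $L$ is regarded as trivial if a circuit of range much smaller than $L$ prepares it from a product state. The ground states of the toric code are the basic examples of nontrivial, or topologically ordered, states: they require range proportional to $L$ \cite{BHV}. Hastings \cite{Hastings} extended this notion to positive temperature by declaring mixtures of trivial states to be trivial. Classical long-range order is thereby permitted, and only long-range entanglement counts as topological order.

The central result about this notion, also from \cite{Hastings}, is that the Gibbs state of a two-dimensional sum of commuting local projectors is trivial at every positive temperature. The proof has two steps. The Boltzmann weight factors over the terms, so the state is a mixture of states in which many terms are absent and the lattice has holes. Once there are holes, the Hamiltonian has only two-body interactions between large cells, and the structure theory of Bravyi and Vyalyi \cite{BV} applies. Both steps depend on exact commutation, and in the discussion of \cite{Hastings} Hastings asks what can happen for arbitrary two-dimensional Hamiltonians.

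For noncommuting Hamiltonians, triviality has since been established at high temperature \cite{BLMT,KYL}, in one dimension \cite{PSBM}, and under uniform clustering and Markov hypotheses \cite{BK}. These results do not cover general two-dimensional systems at low temperature. At arbitrary temperature it is known that certain measures of entanglement between two distant regions decay \cite{KS,NK}, and that Gibbs states satisfy an approximate global Markov property \cite{NK}. Neither fact excludes topological order. Both hold in all dimensions, whereas thermal topological order does occur in dimensions three and four \cite{Zhou,Hastings}.

The goal of this paper is to prove triviality for all finite-range Hamiltonians in two dimensions, at all positive temperatures. We keep Hastings' plan of making holes and cutting between them, but each step needs a different argument. We begin by adapting the global Markov property to separating sets whose width varies (Section \ref{sec:markov}). We then show how to make holes without factoring the Boltzmann weight (Section \ref{sec:holes}). Finally, we cut the lattice into cells and give applications (Section \ref{sec:trivial}). The proof of a separability criterion, which is independent of the lattice, is placed in the Appendix.

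\subsection{Motivation}
There are several reasons for wanting to remove the assumption of commutativity.

\begin{enumerate}
\item Most spin models of physical interest do not commute, and a commuting model generally ceases to commute under an arbitrarily weak field. The absence of thermal topological order in the plane is used as a general principle, and so it should be proved for a class that is closed under such perturbations.

\item The usual argument for that principle is that point-like anyons have finite energy and therefore proliferate. This presupposes a description of the excitations, which a general Hamiltonian does not come with. Some caution is warranted, since two-dimensional Gibbs states can have long-range localizable entanglement \cite{HK}.

\item The commuting proof cannot simply be run with error terms. Approximate quantum Markov chains need not be close to exact ones, and small conditional mutual information does not force the two outer systems to be nearly separable \cite{CSW,FR}. Moreover, large holes are too rare to be of use. The errors near the holes that we can afford are far larger than the inverse dimensions of the cells, so the estimates used for cutting must be free of those dimensions.
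\end{enumerate}

\section{Summary of Main Results}

We first specify the systems under consideration and the meaning of triviality.

\begin{defi}\label{def:H}
Let $\Lambda=(\Z/L\Z)^2$, regarded as a subset of the flat torus $\mathbb{R}^2/L\Z^2$. Each site carries a Hilbert space of dimension at most $d$. A \emph{$(d,a,g)$-Hamiltonian} is a sum $H=\sum_Z h_Z$ of Hermitian terms, where $h_Z$ is supported on a set $Z\subseteq\Lambda$ of diameter at most $a$, and
$$\sum_{Z\ni x}\|h_Z\|\le g\qquad\text{for all }x\in\Lambda.$$
For any Hermitian operator $H'$ we write $\rho(H')=e^{-H'}/\Tr e^{-H'}$.
\end{defi}

Planar regions with open boundary are included: place the region in a larger torus and give the remaining sites dimension one.

\begin{defi}\label{def:trivial}
The \emph{range} of a unitary circuit is its depth times the largest diameter of a gate. A state is \emph{$R$-simple} if it is obtained by attaching finite-dimensional ancillas to the sites, applying a circuit of range at most $R$ to a pure product state, and discarding the ancillas. A state is \emph{$(R,\epsilon)$-trivial} if it is within $\epsilon$, in trace norm, of a convex combination of $R$-simple states.
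\end{defi}

This is the definition of \cite{Hastings}, in the form given there when no bound is placed on the ancillas or on the classical weights. Our main result is the following.

\begin{thm}\label{thm:main}
For all $d,a,g$ and all $0<\beta<\infty$ there is a constant $\gamma$ with the following property. If $m\ge10$ is an integer, $0<\epsilon<1$ and $L\ge(m/\epsilon)^\gamma$, then for every $(d,a,g)$-Hamiltonian $H$ the Gibbs state $\rho(\beta H)$ is $(4L/m,\epsilon)$-trivial.

In particular, with $\alpha=1/(3\gamma)$, every such Gibbs state is $(L^{1-\alpha},L^{-\alpha})$-trivial once $L$ is large enough.
\end{thm}

\begin{rek}
For commuting projectors Hastings obtains a range logarithmic in $L$. We obtain only a power saving, with an exponent that depends on the temperature. This suffices to exclude topological order, but we do not know whether a polylogarithmic range can be achieved in general. We also do not claim that the weights of the mixture form a classical Gibbs measure with bounded interactions.
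\end{rek}

Since $\beta H$ is a $(d,a,\beta g)$-Hamiltonian, we set $\beta=1$ from now on. Let $D(c,r)$ be the closed disc of radius $r$ about a point $c$ of the torus. Let $V_{c,r}=-\sum h_Z$, where the sum is over the terms that meet both $D(c,r)$ and its complement. Adding $V_{c,r}$ to $H$ disconnects the disc, and we then call the disc a \emph{hole}. The next theorem replaces the factorization of the Boltzmann weight.

\begin{thm}\label{thm:hole}
There is a constant $\gamma_0=\gamma_0(d,a,g)$ with the following property. Let $r\ge1$ and $0<\delta\le1/2$, and put $M=(e^r/\delta)^{\gamma_0}$, $p=1/M$ and $D=D(c,M)$. Suppose that $L\ge 10M$ and that
$$H'=\sum_{Z\cap D\ne\emptyset}h_Z+H'',$$
where $H''$ is any Hermitian operator supported outside $D$. Then there is a Hermitian operator $V'$ supported in $D$ such that
$$\big\|\rho(H')-p\,\rho(H'+V_{c,r})-(1-p)\,\rho(H'+V')\big\|_1\le p\delta .$$
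\end{thm}

\begin{rek}
One can read Theorem \ref{thm:hole} as an attempt to make a hole which succeeds with probability $p$. A failed attempt leaves a Gibbs state whose Hamiltonian has changed only inside $D$, so we can try again elsewhere. The error is small compared with $p$, so it remains small over the many attempts that are needed.
\end{rek}

Theorem \ref{thm:main} rules out the anticommuting string operators that characterize a topological code, even after local error correction.

\begin{cor}\label{cor:strings}
Let $\rho$ be a Gibbs state as in the last sentence of Theorem \ref{thm:main}. Let $\rho'$ be obtained from $\rho$ by a circuit of range at most $R'$, using ancillas in a product state. Let $O_1,O_1',O_2,O_2'$ be Hermitian unitaries with $O_1O_2=-O_2O_1$, such that for $j=1,2$ the supports of $O_j$ and $O_j'$ are more than $2(L^{1-\alpha}+R')$ apart. Then
$$\Tr\rho'(O_1O_1'+O_2O_2')\le\sqrt2+2L^{-\alpha}.$$
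\end{cor}

\section{Preliminaries}

Logarithms are natural, and $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. We assume $d\ge2$ and $a\ge1$, and fix $k\ge3$ such that every set of diameter at most $a$ has at most $k$ sites. The letter $K$ denotes positive constants that depend only on $d,a,g$ and may change from line to line.

\subsection{Conditional Independence}
We write $S$ for the von Neumann entropy, $S(A|B)=S(AB)-S(B)$, and
$$I(A:C|B)=S(A|B)-S(A|BC).$$
This conditional mutual information is nonnegative by strong subadditivity. When it is small, $A$ can be erased and rebuilt from $B$.

\begin{thm}[Fawzi and Renner \cite{FR}]\label{thm:FR}
For every state $\rho_{ABC}$ there is a channel $\mathcal R$ from $B$ to $AB$ such that $\|\rho_{ABC}-\mathcal R(\rho_{BC})\|_1\le2\sqrt{I(A:C|B)}$.
\end{thm}

\subsection{Separability}
A state on $A=A_1\cdots A_N$ is \emph{fully separable} if it is a convex combination of states $\sigma_1\otimes\dots\otimes\sigma_N$. Given further systems $X=X_1\cdots X_N$ and a state $\omega$ on $AX$, put
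$$\Delta(\omega)=\sum_{i=1}^N S(A_i|X_i)-S(A|X)\ \ge\ 0 .$$
This is the quantity that defines the conditional entanglement of mutual information \cite{YHW}.

\begin{thm}\label{thm:sep}
For every $N$ and every finite-dimensional state $\omega$ on $AX$ there is a fully separable state $\sigma$ with $\|\omega_A-\sigma\|_1\le30\sqrt{\Delta(\omega)}$.
\end{thm}

\begin{rek}
Wilde \cite{Wilde} proved a bound of this kind that depends on the dimensions of the $A_i$. D.~Yang \cite{Yang} proved Theorem \ref{thm:sep} for $N=2$, with the optimal constant, and dimension-free faithfulness for several parties is the subject of \cite[Section 4]{Mult}. We therefore claim no priority for the statement. The Appendix proves it in the form that we use.
\end{rek}

\subsection{Locality of the Dynamics}
We use the Lieb--Robinson bound \cite{LR} in the following form. If $H$ is a $(d,a,g)$-Hamiltonian and $O,O'$ are supported on sets $Z,Z'$ with $|Z|\le k$, then
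\begin{equation}\label{eq:LR}
\big\|[e^{-itH}Oe^{itH},O']\big\|\le K\|O\|\,\|O'\|\,e^{K|t|-\dist(Z,Z')/K}.
\end{equation}

\section{Markov Properties for Separating Sets of Varying Width}\label{sec:markov}

The global Markov property of \cite{NK} bounds $I(A:C|B)$ by the size of the boundary of $A$ times a function of $\dist(A,C)$. Our separating sets will be long, and narrow in only a few places, so we need each site to be charged according to its own distance from $C$. We must also allow for the operators $V'$ of Theorem \ref{thm:hole}, whose supports are large. Our goal in this section is to obtain both refinements from the main estimate of \cite{NK}, which reads as follows.

\begin{thm}[Nishikawa and Kuwahara {\cite[Eqs.\ (10), (13), (14)]{NK}}]\label{thm:NK}
Let $H=\sum_Zh_Z$ act on finitely many sites of dimension at most $d$, with $|Z|\le k$ for every term. Let $A,B,C$ partition the sites so that no term meets both $A$ and $C$. Put $w_j\equiv1$ for $j\in C$, and for $j\in B$ let
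$$w_j(0)=0,\qquad \frac{dw_j}{d\tau}=2d^k\sum_{Z\subseteq B\cup C,\ Z\ni j}\|h_Z\|\sum_{i\in Z}w_i .$$
Then in the state $\rho(H)$,
$$I(A:C|B)\le\int_{-\infty}^{\infty}\frac{\pi d^k}{2\sinh^2(\pi t/2)}\int_0^{|t|}\sum_{Z\cap A\ne\emptyset}\|h_Z\|\sum_{j\in Z\cap B}\min\{1,w_j(\tau)\}\,d\tau\,dt .$$
\end{thm}

\begin{prop}\label{prop:markov}
Let $A,B,C\subseteq\Lambda$ be disjoint, with $\dist(A,C)>a$. Let $H_0$ be a $(d,a,g)$-Hamiltonian whose terms are supported in $A\cup B\cup C$, and let $H_A$ and $H_C$ be arbitrary Hermitian operators on $A$ and on $C$. Then in the state $\rho(H_0+H_A+H_C)$,
$$I(A:C|B)\le K\sum_{x\in A}e^{-\dist(x,C)/K}.$$
\end{prop}

\begin{proof}
Suppose first that $H_A$ and $H_C$ are sums of terms on at most $k$ sites each, with arbitrary norms and diameters. We allow them to act on extra qubits adjoined to $A$ and to $C$, which are not counted in the sum over $x$. These terms do not meet $B$, so they occur neither in the equations for the $w_j$ nor in the bound of Theorem \ref{thm:NK}.

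Put $\kappa=2kd^kg$ and $n_j=\lceil\dist(j,C)/a\rceil\ge1$ for $j\in B$. The matrix of the linear system for $w$ is nonnegative, has row sums at most $\kappa$, and connects only sites within distance $a$. Hence
$$w_j(\tau)\le\sum_{n\ge n_j}\frac{(\kappa\tau)^n}{n!}\le\kappa\tau\exp(e\kappa\tau+1-n_j).$$
Let $\vartheta=\min\{1,1/(e\kappa)\}$. Since $\min\{1,w\}\le w^\vartheta$, we obtain
$$\int_0^{|t|}\min\{1,w_j(\tau)\}\,d\tau\le K|t|^{1+\vartheta}e^{|t|}e^{-\vartheta n_j},$$
and the right side is integrable against $\sinh^{-2}(\pi t/2)$. If a term contains $x\in A$ and $j\in B$, then $n_j\ge\dist(x,C)/a-1$. Summing over the terms containing each $x$ gives the claim in this case.

The general case follows from the subdivision gadget of Oliveira and Terhal \cite{OT}. Write $H_A$ and $H_C$ as sums of tensor products of one-site Hermitian operators. Write a product on $n\ge4$ sites as $PQ$, where $P$ and $Q$ are products on disjoint sets of $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$ sites. Adjoin a qubit to whichever of $A,C$ contains this term, and replace $PQ$ by
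$$\lambda^2|1\rangle\langle1|+\frac{\lambda}{\sqrt2}(P-Q)\otimes\big(|0\rangle\langle1|+|1\rangle\langle0|\big)+\frac{P^2+Q^2}{2}.$$
The new Hamiltonians are bounded below uniformly in $\lambda$. Their Schur complements on the sector $|0\rangle$ converge to the old Hamiltonian as $\lambda\to\infty$, because $(P^2+Q^2)/2-(P-Q)^2/2=PQ$. Thus their resolvents converge to the old resolvent tensored with $|0\rangle\langle0|$, and the same follows for their Gibbs states. By continuity of entropy it is enough to prove the bound for each fixed $\lambda$. The replacement consists of products on fewer than $n$ sites, so finitely many such steps lead to the case already treated.
\end{proof}

\section{Punctured Gibbs States}\label{sec:holes}

\subsection{Making One Hole}
We now prove Theorem \ref{thm:hole}. The idea is to realize the state with a hole as the linear response of $\rho(H')$ to a local perturbation, and then to apply a small multiple of that perturbation with the opposite sign.

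\begin{proof}[Proof of Theorem \ref{thm:hole}]
Write $V=V_{c,r}$, $\rho=\rho(H')$ and $\sigma=\rho(H'+V)$. Let $b\le Kr$ be the sum of the norms of the terms of $V$. Then $\log\sigma-\log\rho=-V-z$ for a real number $z$ with $|z|\le b$. Define
$$\mathcal J(Y)=\int_0^1\rho^sY\rho^{1-s}\,ds,\qquad \cL(Y)=(\log\sigma)Y-Y\log\rho=-[H',Y]-(V+z)Y .$$
H\"older's inequality gives $\|\mathcal J(Y)\|_1\le\|Y\|$. The map $\cL$ is self-adjoint for the Hilbert--Schmidt inner product and commutes with left multiplication by $\sigma^{1/2}$. Moreover
$$Y\rho^{1/2}=\sigma^{1/2}e^{-\cL/2}(Y),\qquad e^{it\cL}(1)=\sigma^{it}\rho^{-it}=:u_t .$$
Put $n=\lceil\log(16/\delta)\rceil$ and $\lambda=e(2gkn+2b)$, so that $e^\lambda\le(e^r/\delta)^K$. We will impose finitely many lower bounds on $M$, each at most $(e^r/\delta)^K$, and these determine $\gamma_0$. The first is $M\ge r+(n+1)a$.

\smallskip
\noindent\emph{Step 1: a moment bound.}
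Expand $\cL^n(1)$ into products of terms $h_Z$ and scalars. Every product that occurs along the way is supported on at most $kn$ sites, all in $D$, and so commutes with $H''$. Each application of $\cL$ therefore multiplies the sum of the products of norms by at most $2gkn+2b$. Hence
$$\|\cL^n(\sigma^{1/2})\|_2\le\|\cL^n(1)\|\le(\lambda/e)^n .$$
Let $\chi(x)=\min\{1,e^{\lambda-x}\}$ and $G=\chi(\cL)(\sigma^{1/2})$. Since $0\le1-\chi(x)\le|x/\lambda|^n$, we have $\|G-\sigma^{1/2}\|_2\le e^{-n}$. As $\|G\|_2\le1$, it follows that
\begin{equation}\label{eq:G}
\|G^*G-\sigma\|_1\le2e^{-n}\le\delta/8 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the perturbation.}
Let $f(x)=e^{x/2}\chi(x)=e^{\lambda/2}e^{-|x-\lambda|/2}$ and $O=f(\cL)(1)$, so that $O\rho^{1/2}=G$. Let $s,s',t$ be independent real random variables, where $s$ and $s'$ have density $1/(2\pi(s^2+1/4))$ and $t$ has density $\pi/(2\cosh^2\pi t)$. Their characteristic functions are $e^{-|x|/2}$ and $(x/2)/\sinh(x/2)$ respectively. Thus $O=e^{\lambda/2}\,\E[e^{-i\lambda s}u_s]$. Define
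\begin{equation}\label{eq:F}
F=\E\big[\rho^{it}O^*O\rho^{-it}\big]=e^{\lambda}\,\E\big[e^{i\lambda(s-s')}u_{t+s}^*u_{t+s'}\big].
\end{equation}
In an eigenbasis of $\rho$, with eigenvalues $\rho_i$, the map $\mathcal J$ multiplies the $(i,j)$ entry by $\sqrt{\rho_i\rho_j}\,\sinh(x/2)/(x/2)$, where $x=\log(\rho_i/\rho_j)$. Therefore
\begin{equation}\label{eq:JF}
\mathcal J(F)=\rho^{1/2}O^*O\rho^{1/2}=G^*G .
\end{equation}

\smallskip
\noindent\emph{Step 3: localization.}
The unitaries $u_\tau$ solve
$$\frac{du_\tau}{d\tau}=-i\,u_\tau\,e^{-i\tau H'}(V+z)e^{i\tau H'},\qquad u_0=1.$$
Let $\tilde u_\tau$ solve the same equation with $H'$ replaced by $H_D=\sum_{Z\subseteq D}h_Z$, and define $\tilde F$ by the last expression in \eqref{eq:F} with $\tilde u$ in place of $u$. Then $\tilde F$ is Hermitian, is supported in $D$, and has norm at most $e^\lambda$.

The difference $H'-H_D$ consists of $H''$, which commutes with all operators on $D$, and of terms crossing the boundary of $D$, whose norms sum to at most $KM$. Two applications of Duhamel's formula, together with \eqref{eq:LR} for $H_D$, give
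$$\|u_\tau-\tilde u_\tau\|\le\tau^2\sup_{|\tau'|\le|\tau|}\big\|[H'-H_D,e^{-i\tau'H_D}Ve^{i\tau'H_D}]\big\|\le K\tau^2Mb\,e^{K|\tau|-(M-r)/K}.$$
The probability that $|t+s|$ or $|t+s'|$ exceeds $T$ is at most $K/T$. If $T$ is a large constant multiple of $e^\lambda/\delta$, this event contributes at most $\delta/16$ to $\|F-\tilde F\|$. If $M$ is at least a large constant multiple of $T+r$, the last display shows that the complementary event also contributes at most $\delta/16$. With \eqref{eq:G} and \eqref{eq:JF} we obtain
$$\|\mathcal J(\tilde F)-\sigma\|_1\le\delta/4 .$$

\smallskip
\noindent\emph{Step 4: conclusion.}
Require $M\ge4e^{2\lambda}/\delta$, and put $V'=p\tilde F$ and $\nu=e^{-H'-V'}/\Tr e^{-H'}$. By H\"older's inequality, the term of order $j$ in the Dyson series for $\nu$ has trace norm at most $\|V'\|^j/j!$. The terms of orders zero and one are $\rho$ and $-\mathcal J(V')$. Since $\|V'\|\le pe^\lambda\le1$,
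$$\|\nu-(\rho-p\sigma)\|_1\le p\delta/4+p^2e^{2\lambda}\le p\delta/2 .$$
Taking traces gives $\|\nu-(1-p)\rho(H'+V')\|_1=|\Tr\nu-(1-p)|\le p\delta/2$, and the theorem follows from the triangle inequality.
\end{proof}

\subsection{Making a Grid of Holes}
Fix $m$ and $\epsilon$ as in Theorem \ref{thm:main}, and set
$$N=m^2,\quad \ell=\frac Lm,\quad \delta=\frac{\epsilon}{6N},\quad r=K_1\log\frac m\epsilon,\quad M=\Big(\frac{e^r}{\delta}\Big)^{\gamma_0},\quad J=\Big\lceil M\log\frac1\delta\Big\rceil .$$
Here $K_1=K_1(d,a,g)$ is a large constant, to be fixed in Section \ref{sec:trivial}. Since $MJ$ is bounded by a fixed power of $m/\epsilon$, we may then choose $\gamma$ so that $L\ge(m/\epsilon)^\gamma$ implies $\ell\ge2000MJ$.

For each of the $N$ grid points $v\in\ell\Z^2/L\Z^2$ we place $J$ candidate centres along a diagonal:
$$c_{v,j}=v+10Mj\,(1,1),\qquad 1\le j\le J .$$
The discs $D(c_{v,j},M)$ are pairwise disjoint, and each lies within distance $\ell/100$ of its grid point.

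\begin{defi}
A \emph{punctured Hamiltonian} is obtained from $H$ as follows. For each $v$, choose one candidate $c_v$ and add $V_{c_v,r}$. Call the discs $D(c_{v,j},M)$ about the other candidates \emph{unused}, and add an arbitrary Hermitian operator on each unused disc.
\end{defi}

\begin{lem}\label{lem:mixture}
The state $\rho(H)$ is within $\epsilon/2$ of a convex combination of Gibbs states of punctured Hamiltonians.
\end{lem}

\begin{proof}
Consider one grid point $v$. Apply Theorem \ref{thm:hole} at $c_{v,1}$, then apply it at $c_{v,2}$ to the component without a hole, and so on. Each application changes the Hamiltonian only inside its own disc, so the hypothesis of the theorem holds at every stage. The errors sum to at most $\sum_{j\ge1}(1-p)^{j-1}p\delta=\delta$. After $J$ attempts the component without a hole has weight $(1-p)^J\le\delta$. Discarding it and renormalizing costs at most $2\delta$. Now treat the next grid point in each remaining component, and continue. The total error is at most $3N\delta=\epsilon/2$.
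\end{proof}

\section{Triviality of Two-Dimensional Gibbs States}\label{sec:trivial}

\subsection{Cutting Between the Holes}
Fix a punctured Hamiltonian. Let $\varrho(x)$ be the distance from $x$ to the nearest centre $c_v$, and let $\Omega=\{x\in\Lambda:\varrho(x)>r\}$ be the set of sites outside the holes. No term joins a hole to its complement. The Gibbs state is therefore the tensor product of a state on each hole and a Gibbs state $\omega$ on $\Omega$.

Join $c_v$ to $c_{v'}$ by a straight \emph{edge} whenever $v$ and $v'$ are neighbours in the grid. Each of the $2N$ edges has length at most $1.02\,\ell$ and is within $2^\circ$ of a coordinate direction. The edges divide the torus into $N$ quadrilaterals of diameter less than $2\ell$. Assigning each site of $\Omega$ to one quadrilateral that contains it, we obtain a partition of $\Omega$ into \emph{cells} $Q_1,\dots,Q_N$.

For an edge $e$, let $n_e(x)\ge\varrho(x)$ be the distance from $x$ to the nearer endpoint of $e$. We surround $e$ by two lenses which narrow towards its endpoints:
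$$T_e=\{x\in\Omega:\dist(x,e)\le n_e(x)/20\},\qquad T_e^+=\{x\in\Omega:\dist(x,e)\le n_e(x)/10\}.$$
Finally, we split each cell into a core and a collar:
$$A_i=Q_i\setminus\bigcup_eT_e,\qquad X_i=Q_i\setminus A_i .$$

\begin{lem}\label{lem:geom}
These sets have the following properties.
\begin{enumerate}
\item The sets $T_e^+$ are pairwise disjoint and have diameter less than $2\ell$.
\item The sites of each unused disc lie in a single core $A_i$ and in none of the $T_e^+$.
\item If $x\in A_i$, then $\dist(x,\Omega\setminus Q_i)\ge\varrho(x)/22$. If $x\in T_e$, then $\dist(x,\Omega\setminus T_e^+)\ge\varrho(x)/22$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be a point of the torus with $\dist(x,e)\le n_e(x)/10$. Since $n_e(x)\le0.51\,\ell+\dist(x,e)$, the point $x$ is within $\ell/10$ of $e$. Unless it is an endpoint, it is seen from either endpoint at an angle less than $6^\circ$ from $e$. Edges with a common endpoint meet at an angle of at least $86^\circ$, and other pairs of edges are at least $0.98\,\ell$ apart. This proves (1).

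An unused disc belonging to $v$ is seen from $c_v$ within $5^\circ$ of a diagonal direction, and it is at least $0.98\,\ell$ from every edge not ending at $c_v$. It therefore contains no point $x$ as above, and in particular it meets no edge. It also meets no hole. This proves (2).

A site $x\in A_i$ is more than $\varrho(x)/20$ from every edge, which gives the first part of (3). If $x\in T_e$ and $y\in\Omega\setminus T_e^+$, then
$$\dist(x,y)\ge\dist(y,e)-\dist(x,e)\ge\frac{n_e(x)-\dist(x,y)}{10}-\frac{n_e(x)}{20},$$
and so $\dist(x,y)\ge n_e(x)/22$.
\end{proof}

We can now complete the proof of the main theorem. As in \cite{BK}, we erase part of the lattice and restore it by local recovery maps. Because of the holes, the part that is not erased is nearly separable.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:mixture} it is enough to show that the Gibbs state of each punctured Hamiltonian is $(4\ell,\epsilon/2)$-trivial. Take $K_1$ so large that $r>22a$. In the state $\omega$, put
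$$I_i=I(A_i:\Omega\setminus Q_i\,|\,X_i),\qquad I_e=I(T_e:\Omega\setminus T_e^+\,|\,T_e^+\setminus T_e).$$
By Lemma \ref{lem:geom}(2), in each of these partitions of $\Omega$ every unused disc lies wholly in one of the two outer sets. By part (3), the outer sets are more than $a$ apart. Thus Proposition \ref{prop:markov} applies. The sets $A_i$ and $T_e$ are all disjoint, so part (3) gives
\begin{equation}\label{eq:eta}
\sum_iI_i+\sum_eI_e\le K\sum_{x\in\Omega}e^{-\varrho(x)/K}\le KNe^{-r/K}=:\eta .
\end{equation}
Note that $\eta$ does not depend on the length $\ell$ of the cuts.

We first separate the cores. Let $A=\bigcup_iA_i$ and $X=\bigcup_iX_i$. By the chain rule and strong subadditivity,
$$\Delta(\omega)=\sum_i\big[S(A_i|X_i)-S(A_i|XA_1\cdots A_{i-1})\big]\le\sum_i\big[S(A_i|X_i)-S(A_i|\Omega\setminus A_i)\big]=\sum_iI_i .$$
Theorem \ref{thm:sep} therefore provides a state $\sigma$, fully separable across $A_1,\dots,A_N$, with $\|\omega_A-\sigma\|_1\le30\sqrt\eta$.

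Next we restore the lenses. By Theorem \ref{thm:FR} there is a channel $\mathcal R_e$ from $T_e^+\setminus T_e$ to $T_e^+$ such that $\mathcal R_e\circ\Tr_{T_e}$ moves $\omega$ by at most $2\sqrt{I_e}$. These channels act on disjoint sets, so their composition sends $\omega$ to $\mathcal R(\omega_A)$, where $\mathcal R=\bigotimes_e\mathcal R_e$. Since channels contract the trace norm,
$$\|\omega-\mathcal R(\sigma)\|_1\le\sum_e2\sqrt{I_e}+30\sqrt\eta\le2\sqrt{2N\eta}+30\sqrt\eta .$$
By \eqref{eq:eta}, this is at most $\epsilon/2$ when $K_1$ is large enough in terms of $d,a,g$.

It remains to describe the circuits. Tensor $\mathcal R(\sigma)$ with the states of the holes. The result is a convex combination of states prepared in two layers. The first layer prepares a state on each core and on each hole, and the second applies the channels $\mathcal R_e$. With ancillas, each layer consists of unitaries on disjoint sets of diameter less than $2\ell$. These states are thus $4\ell$-simple, which proves the first assertion.

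For the second assertion take $\epsilon=L^{-\alpha}$ and $m=\lceil4L^\alpha\rceil$. For large $L$ we have $m\ge10$ and $(m/\epsilon)^\gamma\le5^\gamma L^{2/3}\le L$.
\end{proof}

\begin{rek}
The dimension of the lattice matters because the cells of a planar tiling meet in threes or fours only at points. In three dimensions they do so along lines, and the probability of making a hole along a whole line is exponentially small in its length.
\end{rek}

\subsection{Applications and Examples}
We deduce Corollary \ref{cor:strings} by the argument that Hastings \cite{Hastings} uses to detect nontrivial states.

\begin{proof}[Proof of Corollary \ref{cor:strings}]
Consider an $L^{1-\alpha}$-simple state followed by the given circuit. The backward light cones of $O_j$ and $O_j'$ are disjoint, so in this state $\langle O_jO_j'\rangle=\langle O_j\rangle\langle O_j'\rangle$. Anticommutation gives $\langle O_1\rangle^2+\langle O_2\rangle^2\le1$, and hence $\langle O_1O_1'+O_2O_2'\rangle\le\sqrt2$. This bound passes to convex combinations. The observable has norm at most $2$, so the claim follows from Theorem \ref{thm:main}.
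\end{proof}

\begin{exa} \textbf{(The toric code cannot be extracted locally.)}\\
Let $\Pi$ be the ground space projector of the toric code on the torus. Let $O_1,O_1'$ be parallel noncontractible loops of one type, about $L/2$ apart. Let $O_2,O_2'$ be two such loops of the other type, running in the other direction. Then $O_1O_2=-O_2O_1$, and each $O_jO_j'$ is a product of stabilizers, so $O_1O_1'+O_2O_2'\ge4\Pi-2$. Corollary \ref{cor:strings} gives
$$\Tr\rho'\Pi\le\frac{2+\sqrt2}{4}+o(1)$$
whenever $\rho'$ is obtained by a circuit of range $o(L)$ from a Gibbs state at fixed positive temperature. This holds however the $(d,a,g)$-Hamiltonian is designed, and the design may change with $L$.
\end{exa}

\begin{exa} \textbf{(Ordered and critical magnets.)}\\
Theorem \ref{thm:main} applies to the transverse-field Ising model at every positive temperature, including its ordered phase and its critical line. In the ordered phase the symmetric Gibbs state has connected correlations of order one at distances of order $L$. It is therefore far from every single $o(L)$-simple state. Thus the convex combination in Theorem \ref{thm:main} cannot be dispensed with.
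\end{exa}

\appendix
\section{Proof of the Separability Criterion}

The transfer operator and the entropy inequality in Steps 1 and 2 below follow D.~Yang \cite[Sections 3 and 4]{Yang}. He concludes with a multiplicativity theorem of Nilsson. We conclude instead with the following rescaling lemma, which applies to any number of parties.

Fix $A_1,\dots,A_N$ and a Hermitian operator $W$ on $A$ with $\|W\|\le1$. For $s>0$ let
$$\varphi(s)=\sup_\omega\big[\Tr W\omega_A-\Delta(\omega)/s\big]\in[-1,1],$$
where the supremum is over all finite-dimensional $X_1,\dots,X_N$ and all states $\omega$ on $AX$. We write $D(\cdot\|\cdot)$ for relative entropy.

\begin{lem}\label{lem:rescale}
If $0<s\le1/40$, then $\varphi(s)\le\varphi(s/2)+100s$.
\end{lem}

\begin{proof}
Take a state $\omega$ and put $\phi=\Tr W\omega_A-\Delta(\omega)/s$. We must show that $\varphi(s/2)\ge\phi-100s$. We may assume that $\phi\ge-1$ and, by continuity, that $\omega$ is invertible. Let $\theta_i=\omega_{A_iX_i}$, $\zeta_i=\omega_{X_i}$, $\theta=\bigotimes_i\theta_i$ and $\zeta=\bigotimes_i\zeta_i$, so that
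$$\Delta(\omega)=D(\omega\|\theta)-D(\omega_X\|\zeta).$$

\noindent\emph{Step 1: the transfer operator.}
Let $\bar A_i$ be a copy of $A_i$, and let a bar on an operator denote complex conjugation in a fixed product basis. The map
$$U_i=\sum_{j,j'}|j\rangle\otimes|j'\rangle\otimes\langle j|\theta_i^{1/2}|j'\rangle\,\zeta_i^{-1/2}$$
is an isometry from $X_i$ to $A_i\bar A_iX_i$. Let $U=\bigotimes_iU_i$. For Hermitian $G$ on $A\bar A$ define
$$\cT_G(Y)=\Tr_{A\bar A}[G\,UYU^*].$$
We regard $\cT_G$ as an operator on the real Hilbert space of Hermitian matrices on $X$, with inner product $\langle Y',Y\rangle=\Tr(Y'\zeta^{-1/2}Y\zeta^{-1/2})$. In this proof, norms of such vectors and operators refer to this inner product. If $Y=\zeta^{1/2}y\zeta^{1/2}$, $Y'=\zeta^{1/2}y'\zeta^{1/2}$ and $P,Q$ are Hermitian on $A$, then
\begin{equation}\label{eq:form}
\langle Y',\cT_{P\otimes\bar Q}Y\rangle=\Tr\big[(P\otimes y')\theta^{1/2}(Q\otimes y)\theta^{1/2}\big].
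\end{equation}
Hence $\cT_{P\otimes\bar P}$ is positive semidefinite, and $\cT_{\hat W}$ is self-adjoint, where $\hat W=(W\otimes1+1\otimes\bar W)/2$.

The operator $\cP=\cT_1$ is a tensor product of channels $\cP_i$ on the $X_i$. Each is positive semidefinite by \eqref{eq:form}, and so $0\le\cP_i\le1$. For positive matrices $Y,Y'$ we have $|\langle Y',\cT_GY\rangle|\le\|G\|\langle Y',\cP Y\rangle$. For general $Y$, split $\zeta^{-1/4}Y\zeta^{-1/4}$ into its positive and negative parts, whose sum and difference have the same Hilbert--Schmidt norm, and do the same for $Y'$. This gives $\|\cT_G\|\le\|G\|$.

\smallskip
\noindent\emph{Step 2: a nearly invariant vector.}
Let $P=e^{sW/2}$ and $\cT=\cT_{P\otimes\bar P}$, and note that $P\otimes\bar P=e^{s\hat W}$. For $y>0$, the Gibbs variational principle, the inequality $\Tr e^{2(F+F')}\le\Tr(e^Fe^{F'})^2$ for Hermitian $F,F'$ \cite{Araki}, and \eqref{eq:form} give
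\begin{align*}
D(\omega\|\theta)&\ge2\Tr\omega\log(P\otimes y)-\log\Tr\big(\theta^{1/2}(P\otimes y)\big)^2\\
&\ge s\Tr W\omega_A+2\Tr\omega_X\log y-\log\|\cT\|-\log\Tr(\zeta^{1/2}y)^2 .
\end{align*}
Apply this to $n$ copies, with $y=\xi^{1/2}(\zeta^{\otimes n})^{-1/2}$, where $\xi$ is the pinching of $\omega_X^{\otimes n}$ by the eigenspaces of $\zeta^{\otimes n}$. The last term vanishes, and the second equals $D(\xi\|\zeta^{\otimes n})=nD(\omega_X\|\zeta)+O(\log n)$ by \cite{HP}. Since $\|\cT^{\otimes n}\|=\|\cT\|^n$, letting $n\to\infty$ yields $\log\|\cT\|\ge s\phi$.

Let $Y$ be a unit top eigenvector of $\cT$, and put $q=1-\langle Y,\cP Y\rangle\ge0$ and $v=\langle Y,\cT_{\hat W}Y\rangle$. As $\|e^{s\hat W}-1-s\hat W\|\le s^2$, we have $1+s\phi\le\|\cT\|\le1-q+sv+s^2$. That is,
\begin{equation}\label{eq:qv}
v-q/s\ge\phi-s .
\end{equation}

\smallskip
\noindent\emph{Step 3: a product reference state.}
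Let $t=4s\le1/10$ and let $T$ be an even integer. Each party $i$ starts from $\zeta_i$, applies $U_i$ a total of $3T$ times, and discards $X_i$. It groups the resulting copies of $A_i\bar A_i$ into $T$ consecutive triples, and shuffles each triple by a uniformly random permutation. All the permutations are independent. Call the resulting state $\sigma=\bigotimes_i\sigma_i$. For $n\le T$ and $j\le3$, let \emph{slot} $(n,j)$ be the copy of $A\bar A$ formed by the $j$th members of the $n$th triples of all parties. Define
$$\Xi=\Tr\Big[\sigma\exp\Big(t\sum_n\hat W_{(n,1)}\Big)\Big].$$
For a vector $\mathbf p$ of nonnegative integers write $\cP^{\mathbf p}=\bigotimes_i\cP_i^{p_i}$. Then
$$\Xi=\langle\zeta,\cM^T\zeta\rangle,\qquad\text{where}\qquad \cM=3^{-N}\sum_{\mathbf p\in\{0,1,2\}^N}\cP^{\mathbf 2-\mathbf p}\,\cT_{e^{t\hat W}}\,\cP^{\mathbf p}.$$
The map $\cM$ preserves positive matrices, and it is self-adjoint by the symmetry $\mathbf p\mapsto\mathbf2-\mathbf p$. For every $\mathbf p$ in the sum we have $\|(1-\cP^{\mathbf p})Y\|^2\le\langle Y,(1-\cP^2)Y\rangle\le2q$. Expanding $e^{t\hat W}$ and using \eqref{eq:qv}, we obtain
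$$\langle Y,\cM Y\rangle\ge1-3q+t\big(v-2\sqrt{2q}\big)-t^2\ge1+tv-4q-3t^2\ge1+t\phi-4t^2 .$$
Choose $c$ with $-c\zeta\le Y\le c\zeta$. Then $\langle c\zeta-Y,\cM^T(c\zeta+Y)\rangle\ge0$, and with Jensen's inequality this gives $c^2\Xi\ge\langle Y,\cM^TY\rangle\ge\langle Y,\cM Y\rangle^T$. Since $\log(1+t\phi-4t^2)\ge t\phi-6t^2$, we may fix $T$ so large that
\begin{equation}\label{eq:Xi}
\log\Xi\ge T(t\phi-7t^2).
\end{equation}

\smallskip
\noindent\emph{Step 4: tilting.}
Let $w_{n,j}\in[-1,1]$ be the outcomes of measuring $\hat W$ in every slot of $\sigma$. Their law is invariant under permutations within each triple. Tilt this law by the density $\Xi^{-1}\exp(t\sum_nw_{n,1})$, and let $\mu_j$ be the tilted expectation of $\sum_nw_{n,j}$. By symmetry, $\mu_2=\mu_3$. Given all the unordered pairs $\{w_{n,1},w_{n,2}\}$, the tilted mean of $w_{n,1}-w_{n,2}$ is $x\tanh(tx/2)\le2t$, where $x=|w_{n,1}-w_{n,2}|$. Thus $\mu_1-\mu_2\le2tT$.

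Let $\sigma^{23}$ be the marginal of $\sigma$ on the slots with $j=2,3$. Let $\tau^{23}$ be the state of these slots obtained by measuring only the slots with $j=1$ and reweighting the outcomes by the same density. Let $\sigma^2$ and $\tau^2$ be the marginals on the slots with $j=2$. Data processing and the classical variational principle give
$$0\le D(\tau^{23}\|\sigma^{23})\le t\mu_1-\log\Xi,\qquad D(\tau^2\|\sigma^2)\ge t\mu_2-\log\Xi .$$
Together with \eqref{eq:Xi}, these inequalities imply
\begin{equation}\label{eq:tilt}
D(\tau^{23}\|\sigma^{23})-D(\tau^2\|\sigma^2)\le2t^2T,\qquad \mu_3\ge T(\phi-9t).
\end{equation}

Now add the slots $(1,3),\dots,(T,3)$ one at a time to those with $j=2$. Let $\Delta_n$ be the value of $\Delta$ in the state $\tau^{23}$ when slot $(n,3)$ plays the role of $A$ and the slots already present play the role of $X$. Because $\sigma$ is a product over the parties, the relative entropy to $\sigma$ on any set of slots is the relative entropy to the product of the parties' marginals, plus one relative entropy for each party. The latter do not decrease when a slot is added. So the $n$th addition increases the relative entropy by at least $\Delta_n$, and \eqref{eq:tilt} gives $\sum_n\Delta_n\le2t^2T$.

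Discarding either $\bar A$ or $A$ from slot $(n,3)$ does not increase $\Delta$, and complex conjugation of a state preserves $\Delta$ while exchanging the expectations of $W$ and $\bar W$. By the definition of $\varphi$, the expectation of $\hat W$ in slot $(n,3)$ is therefore at most $\varphi(s/2)+2\Delta_n/s$. Averaging over $n$ and using \eqref{eq:tilt}, we conclude that
$$\varphi(s/2)\ge\phi-9t-4t^2/s=\phi-100s .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $h(W)$ be the maximum of $\Tr W\sigma$ over fully separable $\sigma$. Wilde \cite{Wilde} proved that, for fixed $A_1,\dots,A_N$, the distance from $\omega_A$ to the fully separable states tends to zero with $\Delta(\omega)$, uniformly in the $X_i$. Only states with $\Delta(\omega)\le2s$ matter in the definition of $\varphi(s)$, so $\lim_{s\to0}\varphi(s)\le h(W)$. Iterating Lemma \ref{lem:rescale} now gives $\varphi(s)\le h(W)+200s$. Thus every state $\omega$ satisfies
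$$\Tr W\omega_A-h(W)\le200s+\Delta(\omega)/s\qquad\text{for }0<s\le1/40 .$$
The left side is at most $2$, so this holds for all $s>0$. Optimizing over $s$ bounds the left side by $2\sqrt{200\Delta(\omega)}\le30\sqrt{\Delta(\omega)}$. By the minimax theorem, its maximum over Hermitian $W$ with $\|W\|\le1$ is the trace-norm distance from $\omega_A$ to the fully separable states.
\end{proof}

\end{document}
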